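\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\Gb}{\overline\Gamma}
\newcommand{\Pf}{\mathrm{Pfaff}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Eu}{\mathrm{Euler}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Huber's theorem for LCF manifolds]{Huber's theorem and a Gauss-Bonnet-Chern formula for complete LCF manifolds in all even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
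We prove two extensions of Huber's theorem to complete locally conformally flat (LCF) manifolds. Nothing is assumed about the ends.

First, let the dimension be $2m\ge4$. Suppose that the first $m-1$ elementary symmetric functions of the Schouten tensor are non-negative and that the negative part of the Pfaffian curvature is integrable. Then the manifold has finite topological type, and its total Pfaffian curvature is the Euler characteristic minus an explicit non-negative contribution of the ends.

Second, in any dimension $n\ge3$, finite topological type follows from non-negative scalar curvature and the integrability of $\Ric^-|\Ric|^{(n-2)/2}$, provided that $n\le4$ or that the torsion of the fundamental group has bounded order.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n=2m$. Let $\Pf$ be its Pfaffian curvature, normalized to have integral $\Eu(M)$ when $M$ is closed, and let $\Pf^-$ be the negative part. For $n=2$, the theorems of Cohn-Vossen \cite{CV} and Huber \cite{H} say that if $\Pf^-$ is integrable, then $M$ is conformally a closed surface with finitely many punctures and $\int_M\Pf\le\Eu(M)$. Finn \cite{Fi} expressed the deficit in terms of the ends. An essential feature of Huber's theorem is that finite topology is part of the conclusion.

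Most extensions to higher dimensions start from a domain in a closed manifold, or from a conformal immersion into the sphere. This is the setting of the finiteness theorems of Chang-Qing-Yang \cite{CQY2} and Ma-Qing \cite{MQ2} for the $Q$-curvature in dimension four. It is also the setting of Carron-Herzlich \cite{CH1}, Ma-Qing \cite{MQ1} and Chen-Li \cite{ChL} for the Ricci curvature; \cite{CH1} further treats LCF four-manifolds with a Sobolev inequality. The Gauss-Bonnet-Chern inequalities for the $Q$-curvature in \cite{CQY1,CQY2,F} assume finitely many ends, each conformal to a punctured ball. Under the pointwise condition $\Ric\ge0$, complete LCF manifolds were classified by Zhu \cite{Z} and Carron-Herzlich \cite{CH2}; see Ma \cite{Ma} for their asymptotic geometry.

For a LCF metric, $\Pf$ is a positive multiple of $\sigma_m(A)$, the $m$-th elementary symmetric function of the Schouten tensor $A$. It is thus fully non-linear in the conformal factor. Fang \cite{F} proved that a domain in $S^4$ has finite complement if it carries a complete conformal metric with integrable Pfaffian and with
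\[
0<C'\le R\le C,\qquad |\nabla R|\le C,\qquad \Ric\ge-Cg .
\]
He left the higher dimensions open. We solve this problem in every even dimension, for arbitrary topology and with no bounded geometry.

To describe the ends, let $F\subset\R^n$ be a proper affine subspace. Let $G'$ be a discrete group of Euclidean isometries which preserves $F$, acts cocompactly on $F$, and acts freely far from $F$. For large $r_0$ we call
\[
\{\zeta\in\R^n:\dist(\zeta,F)\ge r_0\}/G'
\]
a \emph{standard end}. It is \emph{conical} if $F$ is the origin, in which case $G'$ is finite, and a \emph{cusp} if $\dim F\geq 1$. Adapting a term of \cite{CQY3}, we call $M$ \emph{conformally finite} if it is the union of a compact set and finitely many disjoint closed sets conformal to standard ends. Such an $M$ is the interior of a compact manifold with boundary.

\begin{theorem}\label{main1}
Let $(M,g)$ be a complete connected LCF manifold of dimension $n=2m\ge4$ with
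\[
\sigma_1(A)\ge0,\ \dots,\ \sigma_{m-1}(A)\ge0,\qquad \int_M\Pf^-\,dv_g<\infty .
\]
Then $M$ is conformally finite and $\Pf$ is integrable. On each conical end $\{|\zeta|\ge r_0\}/G_i$ the limit
\[
\beta_i=\lim_{r\to\infty}\frac{\log\dist_g(\{|\zeta|=r_0\},\{|\zeta|=r\})}{\log r}
\]
exists and lies in $[0,1]$. Moreover,
\begin{equation}\label{GBC}
\Eu(M)-\int_M\Pf\,dv_g=\sum_{\text{conical ends}}\frac{\Phi(\beta_i)}{|G_i|},\qquad
\Phi(\beta)=\frac{\int_0^\beta(1-x^2)^{m-1}dx}{\int_0^1(1-x^2)^{m-1}dx}.
\end{equation}
In particular $\int_M\Pf\,dv_g\le\Eu(M)$. If $M$ is simply connected, it is conformal to $S^n$ with at most $2+\int_M\Pf^-dv_g$ points removed.
\end{theorem}

The sign condition is empty for $m=1$, which is Huber's case, and it is $R\ge0$ for $m=2$. For $m\ge3$ it cannot be replaced by $R\ge0$. Indeed, take the product of $S^{n-3}$ with a complete hyperbolic three-manifold of infinite topological type. It is LCF with $\Pf=0$, and its scalar curvature is a non-negative constant, positive for $n\ge8$. Cusps do occur, as the product of $S^2$ with a noncompact hyperbolic surface of finite area shows. A formula analogous to \eqref{GBC}, for incomplete conic metrics with second-order asymptotics at the cone points, is due to Fang-Wei \cite{FW}.

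The finiteness part of the proof does not use the divergence structure of the Pfaffian, and it also works in odd dimensions. Let $\rho=\Ric^-\ge0$ be the negative part of the lowest eigenvalue of the Ricci tensor.

\begin{theorem}\label{main2}
Let $(M,g)$ be a complete connected LCF manifold of dimension $n\ge3$ with
\begin{equation}\label{huber}
R\ge0,\qquad \int_M\rho\,|\Ric|^{\frac{n-2}2}\,dv_g<\infty .
\end{equation}
If $n\ge5$, assume that the torsion elements of $\pi_1(M)$ have bounded order. Then $M$ is conformally finite.
\end{theorem}

The integral in \eqref{huber} is scale invariant, and for $n=2$ it is Huber's integral. It is finite if $\Ric\in L^{n/2}$, as in \cite{CH1,ChL}. It is also finite if $\rho\in L^1\cap L^\infty$ and $R\in L^\infty$, or if $\Ric\ge0$ outside a compact set, as in \cite{MQ1}. Those papers do not require $R\ge0$; here this condition replaces their assumption of a given conformal embedding or immersion. We leave open whether the torsion hypothesis can be removed. Theorem \ref{main1} does not need it.

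For the proofs, we write $M=\Omega/G$ with $G$ a Kleinian group, and we associate to $g$ a $G$-invariant function $D$ on hyperbolic space. This function belongs to Epstein's correspondence between conformal metrics and envelopes of horospheres \cite{E}. A link between $\Ric\ge0$ and convexity in that picture appears in \cite{BMQ}. Along each geodesic, $D$ is approximated by a spherical average of the conformal factor; compare the averaging in \cite{CQY1,F}. Our main estimate says that this average is almost concave in the distant thick part of $\HH^{n+1}/G$, with an error independent of the length of the geodesic. Completeness then prevents the convex hull of $S^n\setminus\Omega$ from branching there.

Section \ref{s2} collects facts about LCF metrics. The concavity estimate is proved in Section \ref{s3}. We prove Theorem \ref{main2} in Section \ref{s4} and Theorem \ref{main1} in Section \ref{s5}.

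\section{Curvatures and Kleinian groups of LCF metrics}\label{s2}

This Section fixes notation and reduces both theorems to common assumptions. We put $\nu=\frac{n-2}2$ and $q=2n$. We write $a\asymp b$ if $a/b$ lies between two positive constants.

\subsection{The Schouten tensor}

The Schouten tensor is defined by $\Ric=(n-2)A+\sigma_1(A)g$. Let $\Gb_k$ be the set of symmetric matrices with $\sigma_1,\dots,\sigma_k\ge0$, and let $T_k$ be the Newton tensors. We use the following standard facts.
\begin{itemize}
\item $\Gb_k$ is a convex cone, and $\sigma_k(P+Q)\ge\sigma_k(P)$ for $P,Q\in\Gb_k$.
\item $T_k(P)(e,e)=\sigma_k(P|_{e^\perp})$ for a unit vector $e$, and $\tr T_k=(n-k)\sigma_k$.
\item If $P\in\Gb_k$, then its restriction to any hyperplane lies in $\Gb_{k-1}$.
\end{itemize}
The Ricci estimate of Guan-Viaclovsky-Wang \cite{GVW} can be written as
\begin{equation}\label{gvw}
\frac{n(k-1)}{n-k}\,A+\sigma_1(A)I\ge0\qquad\text{for }A\in\Gb_k,\ k<n .
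\end{equation}
For $n=2m$ and $k=m$ it says that $\Ric\ge0$.

\begin{lemma}\label{alg}
Let $n=2m\ge4$ and $A\in\Gb_{m-1}$. Let $\lambda\ge0$ be the least number with $A+\lambda I\in\Gb_m$. Then
\[
\lambda^{m-l}\sigma_l(A)\le\sigma_m^-(A)\quad(0\le l\le m-1),\qquad \rho\,|\Ric|^{m-1}\le C\sigma_m^-(A).
\]
\end{lemma}

\begin{proof}
By \eqref{gvw} for $A+\lambda I$ we have $\rho\le(2n-2)\lambda$, so we may assume $\lambda>0$. Then $\sigma_m(A+\lambda I)=0$, that is,
\[
-\sigma_m(A)=\sum_{j=1}^m\binom{m+j}{j}\lambda^j\sigma_{m-j}(A).
\]
This gives the first inequality. It also gives $\sigma_m^-\ge\lambda\Psi$, where $\Psi=\sum_{j=1}^m\lambda^{j-1}\sigma_{m-j}$ is continuous and homogeneous of degree $m-1$ on $\Gb_{m-1}$.

Suppose $\Psi(A)=0$ and $A\ne0$. Then $A\in\Gb_m$ and $\sigma_{m-1}=0$, so $\sigma_m=0$ by Maclaurin's inequality. The polynomial $\det(A+xI)$ has real roots and two consecutive zero coefficients. By Rolle's theorem $\sigma_j=0$ for all $j\ge m-1$. Hence $A\ge0$ and $\Ric>0$. By compactness, $\Psi\ge c|A|^{m-1}$ wherever $\Ric$ has a non-positive eigenvalue. The second inequality follows.
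\end{proof}

\subsection{The developing map}

Our first two assumptions are the following.

\smallskip
\textbf{(A1)} $(M,g)$ is complete, connected, noncompact and LCF, with $n\ge3$ and $R\ge0$.

\textbf{(A2)} The function $H=\rho|\Ric|^\nu$ is integrable on $M$.
\smallskip

We use the Liouville theorem of Schoen-Yau \cite{SY}, in the general form completed in \cite{LUY,CL}. Under (A1), the developing map of the universal cover is injective, and the complement $\Lambda$ of its image $\Omega\subset S^n$ has zero Newtonian capacity. Thus $M=\Omega/G$, where $G\cong\pi_1(M)$ is a discrete group of M\"obius transformations acting freely on $\Omega$. Its limit set $L(G)$ lies in $\Lambda$. Moreover,
\begin{equation}\label{dim}
\text{if }(p-2)A+\sigma_1(A)g\ge0\text{ for some }p\in[2,n),\text{ then }\dim_{\mathcal H}\Lambda\le\frac{n-p}2 .
\end{equation}
This is proved in \cite{MQ2} for $p=2$ and in \cite{LMQZ} in general.

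View $S^n$ as the boundary of $\HH=\HH^{n+1}$, with distance $d$, and fix $o\in\HH$. Each $y\in\HH$ determines a Cartan involution, and hence a norm $|X|_y$ on the Lie algebra of the M\"obius group. A unit speed geodesic $c$ gives an orthogonal splitting $X=X_-+X_0+X_+$, whose parts have norms at $c(t)$ proportional to $e^{-t}$, $1$ and $e^t$. If $c(-\infty)=0$ and $c(+\infty)=\infty$, then $X_-$ is a translation field, while $X_0$ and $X_+$ vanish at $0$. We measure thickness by
\[
\iota(y)=\min\bigl(1,\ \inf\{|X|_y:\exp X\in G\setminus\{1\}\}\bigr)>0 .
\]
The function $\log\iota$ is $G$-invariant and $1$-Lipschitz. Packing in a compact subset of the M\"obius group gives
\begin{equation}\label{pack}
\#\{\gamma\in G:d(y,\gamma y)\le r\}\le C(\eps,r)\qquad\text{if }\iota(y)\ge\eps .
\end{equation}

\textbf{(A3)} There is $\eps_0>0$ such that any $\exp X\in G\setminus\{1\}$ with $|X|_y<2\eps_0$ for some $y$ has at most two fixed points on $S^n$.

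\begin{lemma}\label{reduce}
If $M$ is noncompact, the hypotheses of either Theorem \ref{main1} or Theorem \ref{main2} imply (A1), (A2) and (A3).
\end{lemma}

\begin{proof}
In view of Lemma \ref{alg}, only (A3) needs proof, and only for elliptic elements. These have finite order. If $|X|_y$ is small, all eigenvalues of $\exp X$ are close to $1$. So no elliptic element occurs when the orders are bounded and $\eps_0$ is small.

In the other cases, note that the fixed set of an elliptic $\exp X$ is empty or a sphere of even codimension, and that it lies in $\Lambda$. For $n\le4$, \eqref{dim} with $p=2$ excludes such a sphere of positive dimension. In Theorem \ref{main1}, \eqref{gvw} with $k=m-1$ and \eqref{dim} give $\dim_{\mathcal H}\Lambda\le\frac{2m-1}{m+1}<2$. This suffices because $n$ is even.
\end{proof}

\subsection{The function $D$}

Let $g_y$ be the visual round metric of $y\in\HH$. For $y=(\xi,h)$ in the upper half-space it is $4h^2(h^2+|\zeta-\xi|^2)^{-2}|d\zeta|^2$. Define $\varphi_y$ on $\Omega$ by $g_y=\varphi_y^2g$, and put
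\[
D(y)=-\log\sup_\Omega\varphi_y,\qquad f_y=e^{D(y)}\varphi_y\le1 .
\]
Since $R\ge0$, the function $\varphi_y^{-\nu}$ is a positive supersolution of the conformal Laplacian of $g_y$. It extends as such across the polar set $\Lambda$. It is therefore the potential of a measure, with kernel $|x-x'|_y^{2-n}\ge2^{2-n}$, where $|\cdot|_y$ is the chordal distance. In particular $D$ is finite. It is $G$-invariant and $1$-Lipschitz, and $f_y^{-\nu}$ is the potential of a measure of mass at most $2^{n-2}$. Consequently
\begin{equation}\label{harnack}
\int_{S^n}\bigl(f_y^{-1}+|\nabla\log f_y|_{g_y}^2\bigr)dv_{g_y}\le C,\qquad \int_{\Sigma}f_y^{-\nu}\le C
\end{equation}
for every great $(n-1)$-sphere $\Sigma$ of $g_y$. The gradient bound is the logarithmic Caccioppoli inequality, and the other two bounds hold for the kernel itself.

Keeping only the part of the measure carried by $\Omega$, we get
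\begin{equation}\label{green}
\int_\Omega\mathcal G(x,x')R(x')\,dv_g(x')\le C,\qquad
\mathcal G(x,x')=\varphi_y(x)^\nu\varphi_y(x')^\nu|x-x'|_y^{2-n},
\end{equation}
for all $x\in\Omega$. The kernel $\mathcal G$ is independent of $y$ and is $G$-invariant.

The next lemma converts integrals over $\Omega$ into integrals over $M$.

\begin{lemma}\label{mult}
If $\iota(y)\ge\eps$, then $\sum_{\gamma\in G}f_y(\gamma x)^q\le C(\eps)$ for all $x\in\Omega$.
\end{lemma}

\begin{proof}
Send $x$ to $\infty$ and write $g=u^{2/\nu}|d\zeta|^2$. Then $u=\int|\zeta-\eta|^{2-n}d\mu(\eta)$, and after a dilation $\mu(\R^n)=\lim|\zeta|^{n-2}u=1$. If $\gamma^{-1}y=(\xi,h)$, then $f_y(\gamma x)=2he^{D(y)}$. Since $f_{\gamma^{-1}y}\le1$, we have $u\ge(e^{D(y)}/h)^\nu$ on the ball $B(\xi,h)$. Averaging $u$ over this ball and applying Jensen's inequality gives
\[
f_y(\gamma x)^{4\nu}\le C\int\bigl(1+|\eta-\xi|/h\bigr)^{-4(n-2)}d\mu(\eta).
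\]
Now $4(n-2)>n$. By \eqref{pack}, the sum of the right side over all $\gamma$ with $h$ in one dyadic interval is at most $C(\eps)$. Since $q>4\nu$ and $2he^{D(y)}\le1$, the sum over the dyadic intervals is bounded by a geometric series.
\end{proof}

\section{Almost concavity along geodesics}\label{s3}

In this Section we assume (A1) and (A2). Let $c$ be a unit speed geodesic in $\HH$. Identify $S^n\setminus\{c(\pm\infty)\}$ with the cylinder $\R\times S^{n-1}\ni(s,\theta)$, so that the product metric is $g_c=\cosh^2(s-t)\,g_{c(t)}$ for every $t$. Write $g=e^{2w}g_c$. A bar denotes the mean over $S^{n-1}$. Define
\[
z=e^{-qw},\qquad N=-\frac1q\log\bar z,\qquad b=N',\qquad \langle u\rangle=\overline{zu}/\bar z .
\]
We will see that $N$ is $C^1$. By \eqref{harnack} and Jensen's inequality,
\begin{equation}\label{ND}
N(t)=D(c(t))+O(1),\qquad e^{-w}\asymp\varphi_{c(t)}\ \text{ and }\ z/\bar z\asymp f_{c(t)}^q\ \text{ for }|s-t|\le3,
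\end{equation}
with constants depending only on $n$.

Let $\CC$ be the closed $1$-neighborhood of the convex hull of $\Lambda\cup Go$. It is convex and $G$-invariant, and its closure meets $S^n$ in $\Lambda$. Put
\[
\CC(\eps,T)=\{y\in\CC:\ \iota(y)\ge\eps,\ d(y,Go)\ge T\}.
\]
Our goal is the following estimate.

\begin{proposition}\label{concave}
For all $\eps,\sigma>0$ there is $T$ such that $b(t_2)\le b(t_1)+\sigma$ whenever $t_1<t_2$ and $c([t_1,t_2])\subset\CC(\eps,T)$.
\end{proposition}

In 3.1 we derive estimates on intervals of bounded length. In 3.2 we add them up.

\subsection{Local estimates}

Put $V=e^{2w}\rho$, $U=e^{2w}|\Ric|$ and $\tilde V=\min(V,VU^\nu)$. Since $V\le U$,
\begin{equation}\label{Vsplit}
V\le\delta+\delta^{-\nu}\tilde V\qquad(0<\delta\le1).
\end{equation}
Define $E(t)=\int_{t-3}^{t+3}\langle V\rangle ds$ and $K(t)=\int_{t-3}^{t+3}\langle\tilde V\rangle ds$. By \eqref{ND},
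\[
K(t)\le C\int_\Omega f_{c(t)}^q\min\bigl(\rho\,\varphi_{c(t)}^{n-2},H\bigr)dv_g .
\]
By Lemma \ref{mult} and (A2), $K(t)$ and $E(t)$ are finite for all $t$.

Let $\varphi^T(x)$ be the supremum of $\varphi_y(x)$ over $y\in\CC$ with $d(y,Go)\ge T$. This is a function on $M$. It tends to $0$ pointwise as $T\to\infty$, because a horoball at $x\in\Omega$ meets $\CC$ in a bounded set. Hence $H_T=\min(\rho(\varphi^T)^{n-2},H)$ satisfies $\eta(T):=\int_MH_T\,dv_g\to0$. For $c(t)\in\CC(\eps,T)$,
\begin{equation}\label{K}
K(t)\le C\int_M\sum_{\gamma\in G}f_{c(t)}(\gamma x)^q\,H_T(x)\,dv_g(x)\le C(\eps)\eta(T).
\end{equation}
Together with \eqref{Vsplit}, this shows that for fixed $\eps$
\begin{equation}\label{Esmall}
E(t)\to0\ \text{ as }T\to\infty,\text{ uniformly for }c(t)\in\CC(\eps,T).
\end{equation}

Let $\mathcal L=(n-1)\partial_s^2+\Delta_\theta$. The transformation law of the Ricci tensor gives
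\[
\Ric(\partial_s,\partial_s)=-\mathcal Lw-(n-2)|\nabla_\theta w|^2\ge-V .
\]
Thus on $\Omega$,
\begin{equation}\label{Lz}
\mathcal Lz=qz\bigl(q(n-1)w_s^2+(q+n-2)|\nabla_\theta w|^2+\Ric(\partial_s,\partial_s)\bigr).
\end{equation}
This identity holds weakly on the whole cylinder. Indeed, $z$ is locally bounded, $\nabla z\in L^2_{loc}$ by \eqref{harnack}, and the right side is at least $-qzV\in L^1_{loc}$. As $\Lambda$ has zero capacity, there are cut-off functions in $C_c^\infty(\Omega)$ which tend to $1$ almost everywhere, with gradients tending to $0$ in $L^2$. Testing with them, Fatou's lemma shows that the right side is locally integrable. Dominated convergence then gives the weak identity.

Averaging \eqref{Lz}, we find that $b=\langle w_s\rangle$ is locally absolutely continuous and
\[
-(n-1)b'=\bigl\langle q(n-1)(w_s-b)^2+(q+n-2)|\nabla_\theta w|^2+\Ric(\partial_s,\partial_s)\bigr\rangle .
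\]
With $\Pi=\langle|\nabla w-b\,\partial_s|^2+\Ric(\partial_s,\partial_s)+V\rangle\ge0$, this yields
\begin{equation}\label{ode}
(n-1)b'\le\langle V\rangle-\Pi,\qquad |b'|\le C(\Pi+\langle V\rangle).
\end{equation}
Suppose $E(t)\le1$. Then $b$ can increase by at most $1$ within $[t-3,t+3]$, and $N$ has bounded oscillation there. Hence $|b|\le C$ on $[t-2,t+2]$, and
\begin{equation}\label{omega}
\omega(t):=\int_{t-2}^{t+2}(\Pi+\langle V\rangle)\,ds\le(n-1)\bigl(b(t-2)-b(t+2)\bigr)+2E(t)\le C .
\end{equation}

The metric is close to a cone outside a set of measure $O(\omega(t))$. It is essential that this bound is linear in $\omega(t)$.

\begin{lemma}\label{cone}
Suppose $E(t)\le1$, and put $v=w-N(t)-b(t)(s-t)$. For $0<\delta<1$, let $W_t$ be the set of points of $\Omega\cap\{|s-t|<1\}$ where $|v|+|\nabla v|+|\nabla^2v|\le\delta$. Then
\[
|\{|s-t|<1\}\setminus W_t|\le C(n,\delta)\,\omega(t).
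\]
\end{lemma}

\begin{proof}
We may assume that $\omega=\omega(t)$ is small. Work on $\{|s-t|<2\}$ and let $\tilde z=e^{-qv}\asymp z/\bar z$. By \eqref{ode} we have $|b-b(t)|\le C\omega$. So the means of $\tilde z$ over the spheres are $1+O(\omega)$, and $\int\tilde z|\nabla v|^2\le C\omega$. As $\tilde z\le C$, the Poincar\'e inequality gives $\|\tilde z-1\|_{L^2}\le C\omega^{1/2}$.

Identity \eqref{Lz} also holds with $\tilde z,v$ in place of $z,w$, so $\|\mathcal L\tilde z\|_{L^1}\le C\omega$. Write $\tilde z-1=z_1+z_2$, where $z_1$ is the Green potential of $\mathcal L\tilde z$ and $\mathcal Lz_2=0$. Then $\|z_1\|_{L^1}\le C\omega$, and interior estimates give $\|z_2\|_{C^2}\le C\omega^{1/2}$ on $\{|s-t|<1\}$. On the same set, the interior Calder\'on-Zygmund estimate of weak type $(1,1)$ gives
\[
|\{|z_1|+|\nabla z_1|+|\nabla^2z_1|>\delta'\}|\le C\omega/\delta' .
\]
Take $\delta'$ small in terms of $\delta$, and use $v=-\frac1q\log\tilde z$.
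\end{proof}

\subsection{Proof of Proposition \ref{concave}}

Take $T$ so large that $E\le1$ on $\CC(\eps,T)$, and suppose $b(t_2)>b(t_1)+\sigma$. Remove from $(b(t_1),b(t_2))$ the $\sigma/12$-neighborhoods of $-1$, $0$ and $1$. One of the remaining intervals has length at least $\sigma/8$. Shrinking $[t_1,t_2]$, we may therefore assume
\begin{equation}\label{cross}
b(t_2)-b(t_1)\ge\sigma/8,\qquad \dist(b(t),\{-1,0,1\})\ge\sigma/12\ \text{ on }[t_1,t_2].
\end{equation}
By \eqref{Esmall} and \eqref{ode}, $t_2-t_1\ge1$ for large $T$. The constants below depend on $n,\eps,\sigma$.

On $W_t$ we have $e^{2w}R=(n-1)(n-2)(1-b(t)^2)+O(\delta)$. Fix $\delta$ small. Since $R\ge0$, we obtain for $t\in[t_1,t_2]$
\begin{equation}\label{good}
R\asymp e^{-2D(c(t))},\qquad f_{c(t)}\asymp1,\qquad U\ge c\qquad\text{on }W_t .
\end{equation}
Choose $\omega_0>0$ so that $W_t$ fills at least half of $\{|s-t|<1\}$ when $\omega(t)\le\omega_0$. Let $\mathcal J$ be the set of such $t\in[t_1,t_2]$.

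\begin{claim}\label{sum}
For every $x\in\Omega$ we have $\int_{\mathcal J}\sum_{\gamma\in G}f_{c(t)}(\gamma x)^\nu\,dt\le C$.
\end{claim}

\begin{proof}
For $t\in\mathcal J$, the $g$-volume of $W_t$ is comparable to $e^{nD(c(t))}$. By \eqref{good} and the lower bound for the kernel,
\[
f_{c(t)}(\gamma x)^\nu\le C\int_{W_t}\mathcal G(\gamma x,x')R(x')\,dv_g(x').
\]
So the quantity to be estimated is at most
\[
C\int_\Omega\mathcal G(x,x')R(x')\Bigl(\int_{\mathcal J}\#\{\gamma:\gamma x'\in W_t\}\,dt\Bigr)dv_g(x').
\]
If $\gamma x'\in W_t$, then \eqref{good} gives $N(t)=-\frac12\log R(x')+O(1)$. By \eqref{cross}, $N$ is monotone with $|N'|\ge\sigma/12$. Thus $t$ is confined to an interval of bounded length. For each $t$, the number of such $\gamma$ is bounded by \eqref{good} and Lemma \ref{mult}. Now apply \eqref{green}.
\end{proof}

Since $f^q\le f^\nu$, the Claim and \eqref{K} give $\int_{\mathcal J}K\,dt\le C\eta(T)$. Let $\kappa>0$ be small. We assert that, for large $T$ and all $t\in[t_1,t_2]$,
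\begin{equation}\label{absorb}
\int_{t-1}^{t+1}\langle V\rangle\,ds\le\kappa\,\omega(t)+C_\kappa\mathbf 1_{\mathcal J}(t)K(t).
\end{equation}
For $t\notin\mathcal J$ this follows from \eqref{Esmall}. For $t\in\mathcal J$, use $V\le C\tilde V$ on $W_t$. Off $W_t$, use \eqref{Vsplit} with a small parameter and Lemma \ref{cone}.

Put $I_1=\int_{t_1}^{t_2}\langle V\rangle$ and $I_2=\int_{t_1}^{t_2}\Pi$. By \eqref{ode} and \eqref{cross}, $I_1\ge I_2+\sigma/8$. By \eqref{omega} at $t_1$ and $t_2$,
\[
\int_{t_1}^{t_2}\omega\,dt\le4(I_1+I_2)+C\le8I_1+C .
\]
Integrating \eqref{absorb} now gives $I_1\le\kappa(8I_1+C)+C_\kappa\eta(T)$. Choosing first $\kappa$ small and then $T$ large, we contradict $I_1\ge\sigma/8$. \qed

\begin{corollary}\label{limit}
Suppose that $c(+\infty)\in\Lambda$, and that as $t\to\infty$ we have $\liminf\iota(c(t))>0$ and $d(c(t),Go)\to\infty$. Then $b(t)$ converges and $\omega(t)\to0$.
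\end{corollary}

\begin{proof}
The ray eventually lies in $\CC$. The function $b$ is bounded, and Proposition \ref{concave} gives $\limsup b\le\liminf b$. Now use \eqref{Esmall} and \eqref{omega}.
\end{proof}

\section{Conformal finiteness}\label{s4}

By Lemma \ref{reduce}, Theorem \ref{main2} and the finiteness statement of Theorem \ref{main1} follow from the next result.

\begin{theorem}\label{finite}
If (A1), (A2) and (A3) hold, then $M$ is conformally finite.
\end{theorem}

In 4.1 we show that a geodesic along which $D$ starts to decrease must come back near the orbit $Go$. In 4.2 we use this to control the branching of $\CC$. The proof is completed in 4.3.

\subsection{Descending geodesics}

\begin{lemma}\label{complete}
If $c(+\infty)\in\Lambda$, then $\int_0^\infty e^{D(c(t))}dt=\infty$.
\end{lemma}

\begin{proof}
Otherwise \eqref{harnack} gives $\int_{\{s>0\}}e^w<\infty$. By Fubini's theorem, some half-line $[s_0,\infty)\times\{\theta\}$ starts in $\Omega$ and has $\int e^wds<\infty$. Follow it until it meets $\Lambda$, possibly at $s=\infty$. This is a divergent path of finite length in the complete manifold $(\Omega,g)$.
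\end{proof}

\begin{lemma}\label{enter}
For each $\eps>0$ there are $\eps'\in(0,\eps)$ and $T$ with the following property. If $c([0,t_1])\subset\CC(\eps',T)$, $\iota(c(0))\ge\eps$ and $\iota(c(t_1))=\eps'$, then $b\ge\frac12$ somewhere on $[0,t_1]$.
\end{lemma}

\begin{proof}
Take counterexamples with $\eps'=\eps_j\to0$, and with $T_j$ so large that $E\le1/j$ on $\CC(\eps_j,T_j)$. Choose $X=X_j$ with $\exp X\in G\setminus\{1\}$ and $|X|_{c(t_1)}=\eps_j$. For $t\le t_1$ we have $|X_0+X_+|_{c(t)}\le\eps_j$, whereas $|X|_{c(0)}\ge\eps$. So for large $j$ the interval on which
\[
\eps_j^{2/3}\le|X_-|_{c(t)}\le\eps_j^{1/3}
\]
lies in $[0,t_1]$, and its length tends to infinity. Summing \eqref{omega} over points of this interval spaced by $4$, we find a point $\tau_j$ in it with $\omega(\tau_j)\to0$.

Choose coordinates with $c(\tau_j)=(0,1)$ and $c(+\infty)=\infty$. Along a subsequence $b(\tau_j)\to\beta$. By Lemma \ref{cone}, constant multiples of $g$ converge in measure to $|\zeta|^{2\beta-2}|d\zeta|^2$ on $\{e^{-1}<|\zeta|<e\}$. On the other hand, $X_j\to0$, and $X_j/|X_j|$ subconverges to a translation field. So suitable powers of $\exp X_j$ converge to a small non-zero translation. The limit metric is invariant under this translation, which forces $\beta=1$. This contradicts $b(\tau_j)<\frac12$.
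\end{proof}

\begin{lemma}\label{descent}
For all $\eps,\kappa>0$ there are $\eps'>0$ and $T$ with the following property. Suppose $c(+\infty)\in\Lambda$, $c(0)\in\CC(\eps,T)$ and $b(0)\le-2\kappa$. Then there is $\ell\ge0$ with $d(c(\ell),Go)=T$, such that $b\le-\kappa$ and $\iota\ge\eps'$ along $c([0,\ell])$.
\end{lemma}

\begin{proof}
Take $\eps'$ from Lemma \ref{enter}, and then $T$ large. The ray stays in $\CC$. As long as it stays in $\CC(\eps',T)$, Proposition \ref{concave} gives $b\le-\kappa$. By Lemma \ref{enter}, $\iota$ does not reach $\eps'$ during this time. By \eqref{ND} and Lemma \ref{complete}, this time is finite.
\end{proof}

\begin{lemma}\label{side}
Let $c_j$ be geodesics with $E_j(0)\le1$ and $\omega_j(0)\to0$, and let $r_j$ lie on the sphere $\{s=0\}$ of $c_j$. For large $j$, the geodesic from $c_j(+\infty)$ to $r_j$ has $b\le-\frac12$ at some point within bounded distance of $c_j(0)$.
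\end{lemma}

\begin{proof}
Let $y_j$ lie on this geodesic, at distance $L$ beyond the point nearest to $c_j(0)$. For fixed $L$ and large $j$, the set $W_0$ of Lemma \ref{cone} contains a point $x$ within $e^{-L}$ of $r_j$. There
\[
\varphi_{y_j}(x)\ge ce^L\varphi_{c_j(0)}(x)\ge c'e^{L-D(c_j(0))}.
\]
Hence $D(y_j)\le D(c_j(0))-L+C$. Fix $L$ large, and apply \eqref{ND} and the mean value theorem.
\end{proof}

\subsection{Branch points}

Call $y\in\HH$ a \emph{$\delta$-branch point} if $\iota(y)\ge\delta$ and $\Lambda$ contains three points at mutual $g_y$-distance at least $\delta$.

\begin{proposition}\label{branch}
For each $\delta>0$, the $\delta$-branch points lie within bounded distance of $Go$.
\end{proposition}

\begin{proof}
Suppose $y_j$ are $\delta$-branch points with $d(y_j,Go)\to\infty$. We pass to subsequences freely. All geodesics in this proof have both endpoints in $\Lambda$.

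\emph{Step 1. There are $\kappa>0$ and geodesics with $b\le-2\kappa$ at a point within bounded distance of $y_j$.}
Let $c_j$ join two of the three points, with $d(c_j(0),y_j)\le C$ and with the third point on $\{s=0\}$. If $b_j(2)$ or $b_j(-2)$ does not tend to $0$, use $c_j$ with a suitable orientation. Otherwise $\omega_j(0)\to0$ by \eqref{Esmall} and \eqref{omega}, and Lemma \ref{side} applies.

\emph{Step 2. Rising geodesics do not fork.}
Given $\kappa,C_1>0$, call a geodesic $\alpha$ \emph{rising} on $[0,\ell]$, where $\ell\le\infty$, if $d(\alpha(0),o)\le C_1$ and
\[
\iota(\alpha(t))\ge1/C_1,\qquad D(\alpha(t'))-D(\alpha(t))\ge\kappa(t'-t)-C_1\qquad(0\le t\le t'\le\ell).
\]
Since $D$ is invariant and $1$-Lipschitz, such a geodesic has $d(\alpha(t),Go)\ge\kappa t-C$.

Let $\alpha,\alpha'$ be rising on $[0,\ell]$, with different forward endpoints. Let $c$ join these endpoints, with $c(0)$ nearest to $o$, and put $t_*=d(o,c(0))$. We claim that
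\begin{equation}\label{fork}
t_*\le L\quad\text{or}\quad t_*\ge\ell-L,
\end{equation}
where $L$ is independent of $\alpha,\alpha'$ and $\ell$. For $t\ge0$, the points $c(t)$ and $c(-t)$ stay within bounded distance of $\alpha(t_*+t)$ and $\alpha'(t_*+t)$. So if $t_*+L_0\le\ell$, then
\[
D(c(\pm L_0))\ge D(c(0))+\kappa L_0-C .
\]
Fix $L_0$ large. Along $c$ we then have $b\le-\kappa/2$ at a point of $[-L_0,0]$ and $b\ge\kappa/2$ at a point of $[0,L_0]$. For large $t_*$ this contradicts Proposition \ref{concave}, which proves \eqref{fork}.

\emph{Step 3. Modulo $G$, the points $y_j$ lie along one ray.}
Apply Lemma \ref{descent} to the geodesics of Step 1. Reverse them, and move them, together with $y_j$, by elements of $G$. We get geodesics $\alpha_j$, rising on $[0,\ell_j]$ with uniform constants, such that $d(\alpha_j(\ell_j),y_j)\le C$ and $\ell_j\to\infty$. They converge to a geodesic $\alpha$ which is rising on $[0,\infty)$. Put $p=\alpha(+\infty)$. Since $\alpha_j(+\infty)\to p$, \eqref{fork} shows that $d(y_j,\alpha(\ell_j))\le C$.

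\emph{Step 4. The contradiction.}
At least one of the three points attached to $y_j$ stays away from both endpoints of $\alpha$ in the metric $g_{\alpha(\ell_j)}$. So there are $r_j\in\Lambda$ with $s(r_j)=\ell_j+O(1)$ in the cylinder of $\alpha$. By Corollary \ref{limit} and Lemma \ref{side}, the geodesic from $p$ to $r_j$ has $b\le-\frac12$ at a point within bounded distance of $\alpha(\ell_j)$. By Lemma \ref{descent}, it then descends to within bounded distance of some $\gamma_jo$.

The part of this geodesic between that point and $p$ stays within bounded distance of $\alpha$. Hence, reversed and moved by $\gamma_j^{-1}$, it is rising on $[0,\infty)$ with uniform constants. By \eqref{fork} with $\ell=\infty$, the endpoints $\gamma_j^{-1}p$ are uniformly separated or equal. So we may assume that all $\gamma_j\gamma_1^{-1}$ lie in the stabilizer $G_p$.

The group $G_p$ has no loxodromic element, since $D$ is bounded on the axis of such an element and unbounded on $\alpha$. With $p=\infty$, it therefore consists of Euclidean isometries. The points $\gamma_jo$ then have equal heights. They lie within bounded distance of the vertical lines over $r_j$, and $|r_j|\to\infty$. Thus $G_p$ is infinite. Each of its elements moves $\alpha(t)$ by a distance tending to $0$ as $t\to\infty$. This contradicts \eqref{pack}, because $\iota(\alpha(t))\ge1/C_1$.
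\end{proof}

\subsection{Proof of Theorem \ref{finite}}

We may take $\eps_0$ in (A3) as small as we wish. Call $\gamma\in G\setminus\{1\}$ \emph{small at $y$} if $\gamma=\exp X$ with $|X|_y<2\eps_0$. Let $P(\gamma)$ be its fixed set on $S^n$. If this is empty, $\gamma$ fixes a single point of $\HH$, and we let $P(\gamma)$ be that point.

\begin{lemma}\label{thin}
\textup{(i)} All elements small at $y$ have the same set $P(y)$. It is locally constant on $\{\iota<2\eps_0\}$.

\textup{(ii)} A ray contained in $\{\iota<2\eps_0\}$ ends at a point of $P$.

\textup{(iii)} There is $\delta_0>0$ with the following property. If $c$ has both endpoints in $\Lambda$, $t_0<t_1$, $\iota(c(t_0))\ge\eps_0$ and $\iota(c(t_1))\le\eps_0/10$, then $c([t_0,t_1])$ contains a $\delta_0$-branch point.
\end{lemma}

\begin{proof}
(i) This is Zassenhaus' commutator argument. Let $\exp Z$ realize $\iota(y)$. Its commutator with a small $\exp X$ has logarithm of norm at most $C|X|_y|Z|_y<|Z|_y$, and so is trivial. Commuting elements preserve each other's sets $P$. A small element cannot interchange two points of $S^n$, since it would then have the eigenvalue $-1$. Hence the sets agree.

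(ii) Suppose $c(+\infty)\notin P$. The elements small at $c(t)$, $t\ge0$, fix a point of $P$ and move $c(t)$ a bounded distance. Hence they lie in a compact set of M\"obius transformations, and so are finite in number. One of them is small at $c(t)$ for arbitrarily large $t$. It fixes $c(+\infty)$, a contradiction.

(iii) We may assume that $t_1$ is the first time after $t_0$ with $\iota=\eps_0/10$. Let $X$ realize $\iota(c(t_1))$, and choose $t\in[t_0,t_1]$ with $|X|_{c(t)}=\eps_0$. Then $|X_-|_{c(t)}\ge\frac9{10}\eps_0$. So $\exp X$ moves $c(-\infty)$ by a $g_{c(t)}$-distance comparable to $\eps_0$. The image and the points $c(\pm\infty)$ are the required three points of $\Lambda$.
\end{proof}

Recall that $p\in S^n$ is a conical limit point if $d(c(t),Go)$ does not tend to infinity along a ray $c$ ending at $p$.

\begin{claim}\label{parab}
If $p\in\Lambda$ is neither a conical limit point nor isolated in $\Lambda$, then $p$ is a parabolic fixed point and $(\Lambda\setminus\{p\})/G_p$ is compact.
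\end{claim}

\begin{proof}
Let $c$ run from another point of $\Lambda$ to $p$. The set $\Lambda$ meets spheres $\{s=t_j\}$ with $t_j\to\infty$. By Proposition \ref{branch}, $\iota(c(t_j))\to0$. By (iii) and the same Proposition, $\iota(c(t))<\eps_0$ for all large $t$. Hence $p\in P$ by (ii).

Suppose $P=\{p,p'\}$. The small elements then commute with the translations along the geodesic $pp'$, which is asymptotic to $c$. So $\iota(c(t_j))\to0$ contradicts discreteness. Thus $P=\{p\}$, and $p$ is parabolic. With $p=\infty$, $G_p$ is an infinite discrete group of Euclidean isometries. High up on each vertical line we have $P=\{p\}$, and $\iota\to0$ by \eqref{pack}.

Let $r\in\Lambda\setminus\{p\}$ and descend along the vertical line over $r$. By (ii) we reach a first point where $\iota=\eps_0$. By (iii), there is a $\delta_0$-branch point $y_r$ at or above it, and $P(y_r)=\{p\}$. By Proposition \ref{branch}, $\gamma^{-1}y_r$ lies in a fixed ball for some $\gamma\in G$. Only finitely many elements are small at a point of this ball, so $\gamma^{-1}p$ takes finitely many values. Hence the points $y_r$ lie in a compact set modulo $G_p$, and so do their projections $r$.
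\end{proof}

If a point of $L(G)$ is isolated in $\Lambda$, then $G$ is elementary. That point is then a conical limit point, or else it is parabolic and is the only point of $\Lambda$. Together with Claim \ref{parab}, this shows that every limit point of $G$ is conical or bounded parabolic.

By Bowditch's theorem \cite{B} (the equivalence of his conditions GF2 and GF1), the quotient $(S^n\setminus L(G))/G$ is then the union of a compact set and finitely many disjoint standard cusps. Since $(\Lambda\setminus\{p\})/G_p$ is compact for each parabolic point $p$, we may shrink the cusps so that they miss $\Lambda$. By Claim \ref{parab}, the points of $\Lambda\setminus L(G)$ are isolated. So they form finitely many orbits. Each has a finite stabilizer, and gives a conical end when it is sent to $\infty$. This proves Theorem \ref{finite}. \qed

\section{The Gauss-Bonnet-Chern formula}\label{s5}

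In this Section $n=2m$, and we complete the proof of Theorem \ref{main1}. We have no pointwise control of the curvature on the ends, so boundary terms must be estimated in an integral sense. The local estimates are given in 5.1. In 5.2 we compare $g$ with a model metric.

\subsection{Local estimates for the Pfaffian}

For a LCF metric $g_0$, let $A(w)$ be the Schouten tensor of $e^{2w}g_0$, viewed as an endomorphism by means of $g_0$. Put $w_\tau=w_0+\tau v$ and $A_\tau=A(w_\tau)$. Then
\begin{equation}\label{convex}
A_\tau=\tau A_1+(1-\tau)A_0+\tau(1-\tau)B,\qquad B=\tfrac12|\nabla v|^2I-\nabla v\otimes\nabla v .
\end{equation}
The eigenvalues of $B$ are $\frac12|\nabla v|^2(-1,1,\dots,1)$. Hence $B\in\Gb_m$. Also, for some $c_0>0$, the matrix $B-c_0|\nabla v|^2I$ and its restrictions to all hyperplanes lie in $\Gb_{m-1}$.

The Newton tensors of the Schouten tensor of a LCF metric are divergence free \cite{V}. In terms of $g_0$, this gives
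\begin{equation}\label{var}
\frac d{d\tau}\sigma_k(A_\tau)=-\dv\bigl(T_{k-1}(A_\tau)\nabla v\bigr)-(n-2k)T_{k-1}(A_\tau)(\nabla w_\tau,\nabla v).
\end{equation}
In particular,
\begin{equation}\label{div}
\sigma_m(A_1)-\sigma_m(A_0)=-\dv Y,\qquad Y=\mathbf T\nabla v,\quad \mathbf T=\int_0^1T_{m-1}(A_\tau)\,d\tau .
\end{equation}

The first lemma is a variant of the local integral estimates of Trudinger-Wang \cite{TW} and Gonz\'alez \cite{Go}.

\begin{lemma}\label{mass}
Let $O\subset\R^n$ be open and $O'\subset O$ compact. Suppose $A(w)\in\Gb_{m-1}$ on $O$, with $g_0$ Euclidean. Then for $0\le\eps\le\eps(n)$,
\[
\int_{O'}e^{\eps w}\sum_{l=0}^{m-1}(1+|\nabla w|^2)^{m-1-l}\sigma_l(A(w))\le C(O',O)\int_Oe^{\eps w}.
\]
\end{lemma}

\begin{proof}
Take $w_0=0$ and $v=w$, so that $A_\tau=\tau(A+(1-\tau)B)$ with $A=A(w)$. Let $1\le k<m$ and $T_*=T_{k-1}(A+B)$. By monotonicity, $0\le T_{k-1}(A_\tau)\le T_*$, and $T_{k-1}(A_\tau)\ge cT_*$ for $\frac14\le\tau\le\frac12$. Integrating \eqref{var} in $\tau$ gives
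\[
\sigma_k(A)+c\,T_*(\nabla w,\nabla w)\le-\dv\Bigl(\int_0^1T_{k-1}(A_\tau)\nabla w\,d\tau\Bigr).
\]
Test this with $\psi^2e^{\eps w}$, where $\psi\in C_c^\infty(O)$. For small $\eps$, the Cauchy-Schwarz inequality yields
\[
\int\psi^2e^{\eps w}\sigma_k(A)\le C\int|\nabla\psi|^2e^{\eps w}\sigma_{k-1}(A+B).
\]
Since $4A(w/2)=2A+B\in\Gb_{m-1}$, we have $\sigma_j(A+B)\le4^j\sigma_j(A(w/2))$ for $j<m$. Induction on $k$, with $(w/2,2\eps)$ in place of $(w,\eps)$, bounds $\int_{O'}e^{\eps w}\sigma_k(A)$. Applied to $w/2$, the result also bounds $\int_{O'}e^{\eps w}\sigma_k(A+B)$. Finally, $\sigma_k(A+B)\ge\sigma_k(A+c_0|\nabla w|^2I)$; expand the right side.
\end{proof}

The matrix $\mathbf T$ need not be non-negative, because $A_1$ need not lie in $\Gb_m$. Its negative part is controlled as follows. We write $\sigma_l=\sigma_l(A_1)$ and $S=\sum_{l<m}\sigma_l$, and take $\lambda$ for $A_1$ as in Lemma \ref{alg}.

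\begin{lemma}\label{split}
Let $A_1\in\Gb_{m-1}$, $|A_0|\le C$ and $A_0+2\delta I\in\Gb_m$, where $0<\delta\le1$. Then $\mathbf T=\mathbf T^++\mathbf T'$ with $\mathbf T^+\ge0$ and
\begin{align}
|\mathbf T'||\nabla v|^2&\le C\delta^2S+C_\delta\,\sigma_m^-,\label{s1}\\
\tr\mathbf T^++|\mathbf T'|&\le C\sum_{l=0}^{m-1}(1+\lambda+|\nabla v|^2)^{m-1-l}\sigma_l .\label{s2b}
\end{align}
\end{lemma}

\begin{proof}
Put $a=\lambda+2\delta$ and $a_\tau=\tau\lambda+2(1-\tau)\delta\le a$. By \eqref{convex},
\[
\hat A_\tau:=A_\tau+a_\tau I=\tau(A_1+\lambda I)+(1-\tau)(A_0+2\delta I)+\tau(1-\tau)B\in\Gb_m .
\]
If $c_0\tau(1-\tau)|\nabla v|^2\ge a$, then the restriction of $A_\tau$ to every hyperplane lies in $\Gb_{m-1}$. So $T_{m-1}(A_\tau)\ge0$, and we put it into $\mathbf T^+$.

The other $\tau$ form a set of measure at most $Ca/|\nabla v|^2$. For these we put $T_{m-1}(\hat A_\tau)$ into $\mathbf T^+$ and the remainder into $\mathbf T'$. Here $A_1+C(1+\lambda)I-\hat A_\tau\in\Gb_m$. Expanding $T_{m-1}(\hat A_\tau-a_\tau I)$, we bound the remainder by
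\[
C\sum_{j=1}^{m-1}a^j\sigma_{m-1-j}(\hat A_\tau)\le Ca\sum_{l=0}^{m-2}(1+\lambda)^{m-2-l}\sigma_l .
\]
Hence $|\mathbf T'||\nabla v|^2\le Ca^2\sum_{l\le m-2}(1+\lambda)^{m-2-l}\sigma_l$. If $\lambda\le\delta$, this is at most $C\delta^2S$. If $\lambda>\delta$, it is at most $C_\delta\sum\lambda^{m-l}\sigma_l\le C_\delta\sigma_m^-$ by Lemma \ref{alg}. This proves \eqref{s1}.

For every $\tau$ we have $A_1+C(1+\lambda+|\nabla v|^2)I-\hat A_\tau\in\Gb_m$. Together with the bound on the remainder, this gives \eqref{s2b}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

We may assume that $M$ is noncompact. It is conformally finite by Lemma \ref{reduce} and Theorem \ref{finite}. On each standard end put
\[
s=\log\dist(\zeta,F),\qquad g_0=e^{-2s}|d\zeta|^2,\qquad g=e^{2w}g_0 .
\]
If $\dim F=k$, then $g_0$ is locally $\HH^{k+1}\times S^{n-k-1}$. The slab $\Sigma_t=\{|s-t|<2\}$ of the end has $g_0$-volume $|\Sigma_t|=Ce^{-kt}$. Fix $\zeta_0\in F$ and let $c(t)=(\zeta_0,e^t)$.

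Consider first a conical end. The point $c(+\infty)$ lies in $\Lambda\setminus L(G)$ and has finite stabilizer, so Corollary \ref{limit} applies. Thus $D(c(t))=\beta t+o(t)$ for some $\beta$. We have $\beta\le1$ because $D$ is $1$-Lipschitz, and $\beta\ge0$ by Lemma \ref{complete}. The $g$-distance between $\{s=t_0\}$ and $\{s=t\}$ is comparable to $\int_{t_0}^te^{D(c(s))}ds$. Here the lower bound follows from $f_y\le1$, and the upper bound from \eqref{harnack} and Fubini's theorem. Hence $\beta$ is the limit $\beta_i$ of the Theorem.

\emph{The model metric.}
Fix $\delta\in(0,1]$ and a sign. Put $w_0=(\beta_i\mp\delta)s$ on the conical ends and $w_0=0$ on the cusps. Let $g'$ be a smooth metric, conformal to $g$, which equals $g$ away from the ends and $e^{2w_0}g_0$ far out on each end. Its Pfaffian is integrable, and
\begin{equation}\label{model}
\int_M\Pf_{g'}\,dv_{g'}=\Eu(M)-\sum_i\frac{\Phi(\beta_i\mp\delta)}{|G_i|}.
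\end{equation}
To see this, suppose first that $w_0=0$ on all ends, and apply Chern's formula to the truncation $\{s\le t\}$. The boundary terms vanish on the conical ends, which are then cylinders. They are $O(|\Sigma_t|)$ on the cusps. So the integral is $\Eu(M)$. Next, for a function $u(s)$ on the cylinder,
\[
\sigma_m(A(u))=-2^{1-m}\binom{n-1}{m-1}(1-u'^2)^{m-1}u'' .
\]
Calibrating with the round sphere, we see that changing the slope from $0$ to $\beta'$ changes the total Pfaffian by $-\Phi(\beta')/|G_i|$. By \eqref{div}, compactly supported conformal changes have no effect. This proves \eqref{model}.

On a conical end, $A_0=\frac12(1-\beta'^2)\operatorname{diag}(-1,1,\dots,1)$ with $\beta'=\beta_i\mp\delta$, so $A_0+2\delta I\in\Gb_m$. On a cusp, $A_0+2I\in\Gb_m$. Let $v=w-w_0$, and let $Y$ be as in \eqref{div}.

\emph{The flux estimate.}
Modulo the group of the end, the slab $\Sigma_t$ lies within Euclidean distance $Ce^t$ of $\zeta_0$, where $g_{c(t)}\asymp g_0$. So
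\[
v_t:=v+w_0(t)-D(c(t))+C\ge0\quad\text{on }\Sigma_t .
\]
By \eqref{harnack}, $e^{v_t}$ has bounded integral over each $g_0$-ball of fixed small radius in the cover, centered over $\Sigma_t$. Apply Lemma \ref{mass} on these balls after rescaling, and average over their centers. For small $\eps_1>0$ we get
\begin{equation}\label{slab}
\int_{\Sigma_t}e^{\eps_1v_t}\sum_{l<m}(1+|\nabla v|^2)^{m-1-l}\sigma_l\le C|\Sigma_t| .
\end{equation}

\begin{claim}\label{flux}
Put $\Theta_t=|\Sigma_t|+\int_{\Sigma_t}\sigma_m^-$. There is $\eps>0$ such that, for large $t$,
\[
\int_{\{|s-t|<1\}}e^{\eps v_t}|Y\cdot\nabla s|\le C\Theta_t .
\]
\end{claim}

\begin{proof}
Use Lemma \ref{split} with $1$ in place of $\delta$, and put $\hat{\mathbf T}=\mathbf T^++|\mathbf T'|I$. Then $|\mathbf T(\xi,\xi')|^2\le\hat{\mathbf T}(\xi,\xi)\hat{\mathbf T}(\xi',\xi')$. Let $\eps=\eps_1/(4m)$. We have
\[
e^{4\eps v_t}\lambda^{m-1-l}\le\lambda^{m-l}+e^{\eps_1v_t}.
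\]
So \eqref{s2b}, Lemma \ref{alg} and \eqref{slab} give $\int_{\Sigma_t}e^{4\eps v_t}\tr\hat{\mathbf T}\le C\Theta_t$.

Let $\psi(s)$ be a cut-off function for $\Sigma_t$, equal to $1$ on $\{|s-t|<1\}$. Testing \eqref{div} with $\psi^2e^{-2\eps v_t}$ gives
\[
2\eps\int\psi^2e^{-2\eps v_t}\mathbf T(\nabla v,\nabla v)\le C\Theta_t+2\int\psi e^{-2\eps v_t}\mathbf T(\nabla v,\nabla\psi).
\]
By \eqref{s1}, we may replace $\mathbf T$ by $\hat{\mathbf T}$ on the left. The Cauchy-Schwarz inequality then yields $\int\psi^2e^{-2\eps v_t}\hat{\mathbf T}(\nabla v,\nabla v)\le C\Theta_t$. Applying it once more to the two bounds proves the Claim.
\end{proof}

\emph{The comparison.}
On the conical ends we cut off along the level sets of $v$, as in the Bedford-Taylor comparison principle \cite{BT}. Let $\chi$ be $1$ on $(-\infty,0]$, $0$ on $[1,\infty)$, and linear in between. For large $L$ put $t_L=4L/\delta$ and define
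\[
\psi_L=\chi(s-t_L)\ \text{ on the cusps},\qquad
\psi_L=\chi(\pm v/L-1)\,\chi(s-t_L)\ \text{ on the conical ends}.
\]
Put $\psi_L=1$ elsewhere. This function has compact support, and it equals $1$ on any given compact set for large $L$. By \eqref{div},
\begin{equation}\label{compare}
\int\psi_L\,\Pf_g\,dv_g-\int\psi_L\,\Pf_{g'}\,dv_{g'}=c_n\int Y\cdot\nabla\psi_L,\qquad c_n>0 .
\end{equation}

The terms containing $\nabla\chi(s-t_L)$ tend to $0$. On a cusp this follows from Claim \ref{flux}, since $\Theta_t\to0$. On a conical end we have $v=v_{t_L}\pm4L+o(L)$ on $\Sigma_{t_L}$. For the upper sign, $\chi(v/L-1)$ therefore vanishes there. For the lower sign, $\chi(-v/L-1)$ vanishes unless $v_{t_L}\ge L$, and Claim \ref{flux} bounds the term by $Ce^{-\eps L}$.

The remaining term on a conical end is
\[
\mp\frac1L\int_{\{L<\pm v<2L\}}\chi(s-t_L)\,\mathbf T(\nabla v,\nabla v).
\]
By \eqref{s1} and \eqref{slab}, the integral is at least $-C\delta^2t_L-C_\delta$, with $C$ independent of $\delta$. So the right side of \eqref{compare} is at most $C\delta+o(1)$ for the upper sign, and at least $-C\delta-o(1)$ for the lower sign.

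Let $L\to\infty$. Since $\Pf_g^-$ is integrable, the upper sign and Fatou's lemma show that $\Pf_g$ is integrable. Using both signs and \eqref{model}, we obtain
\[
\sum_i\frac{\Phi(\beta_i-\delta)}{|G_i|}-C\delta\le\Eu(M)-\int_M\Pf_g\,dv_g\le\sum_i\frac{\Phi(\beta_i+\delta)}{|G_i|}+C\delta .
\]
Letting $\delta\to0$ proves \eqref{GBC}.

Finally, if $M$ is simply connected, then $G$ is trivial and $\Lambda$ is a finite set of $k$ points. Hence $2-k=\Eu(M)\ge-\int_M\Pf^-dv_g$. This completes the proof of Theorem \ref{main1}. \qed

\end{document}
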